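\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\PP{{\mathbb P}}
\def\cP{{\mathcal P}}
\def\cG{{\mathcal G}}
\def\cS{{\mathcal S}}
\def\cR{{\mathcal R}}
\def\cK{{\mathcal K}}
\def\cJ{{\mathcal J}}
\def\rk{{\rm rk}\,}
\def\ord{{\rm ord}}

\begin{document}

\title{The additive complexity of rational functions:
computability and sharp lower bounds for integer polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a rational function of degree at most $d$ in $m$ variables over a field of characteristic zero.
We prove that if $f$ can be computed with $A$ additions and any number of multiplications and divisions,
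then it can be computed with $A$ additions and $(m+A)^{O(1)}\log(2d)$ operations in total.
It follows that the additive complexity over $\R$ or $\C$ is computable in polynomial space.
We show that its division-free version is computable as well.
We also prove that almost all integer polynomials of degree $n$ with $n^8$-bit coefficients require exactly $n$ additions,
improving the lower bound of order $\sqrt n$ due to Borodin and Cook.
\end{abstract}

\section{Introduction}

The number of additions needed to evaluate a polynomial, the other operations being free,
is one of the oldest measures in algebraic complexity theory.
It also controls the number of real and $p$-adic zeros \cite{BC}, \cite{Risler}, \cite{Rojas}.
General accounts can be found in \cite{BCS} and \cite{Grigoriev}.

Let $K$ be a field and let $f\in K(x_1,\dots,x_m)$ be non-zero.
A {\it representation of $f$ of length $A$} is a sequence of identities between non-zero rational functions
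\begin{equation}\label{repr}
U_1=M_1+M_1',\quad\dots,\quad U_A=M_A+M_A',\qquad f=M_{A+1},
\end{equation}
where each of $M_i,M_i'$ is a constant from $K^*$ times a product of integer powers of
$x_1,\dots,x_m,U_1,\dots,U_{i-1}$.
The {\it additive complexity} $L_+(f)$ is the least length of a representation.
Equivalently, it is the least number of additions and subtractions in a straight-line program for $f$ with constants from $K$.
If $f$ is a polynomial and only non-negative exponents are allowed, we get the
{\it division-free additive complexity} $L_+^{\rm df}(f)\ge L_+(f)$; see \cite{BB} for both notions.

By Horner's rule, $n$ additions suffice for a polynomial of degree $n$ in one variable.
E.~Belaga \cite{Belaga} showed that $n$ are necessary if the coefficients are algebraically independent.
His argument counts parameters, and places the easier polynomials in a union of proper subvarieties,
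one for each choice of the exponents.
This union is countably infinite, so the argument says nothing about rational coefficients.
A.~Borodin and S.~Cook \cite{BC} proved that some polynomials with rational coefficients need order $\sqrt n$ additions.
C.~Schnorr and J.-P.~Van de Wiele \cite{SW} obtained a bound of order $\sqrt n/\log n$ for coefficients $0$ and $1$,
and the bound $n$ for suitable algebraic coefficients; see also \cite{RW}.
To our knowledge, $\sqrt n$ has remained the best known order over $\Q$.

The exponents cause a second difficulty.
The total and the multiplicative complexity of a given function can be found by examining finitely many types of programs,
whereas there are infinitely many types with $A$ additions.
D.~Grigoriev and M.~Karpinski \cite{GK} describe the computability of the additive complexity as a well-known open problem,
and solve its analogue for programs that may extract roots, that is, use rational exponents.
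According to J.M.~Rojas \cite{Rojas}, who restates the problem in the division-free setting,
their algorithm takes triply exponential time.

Both difficulties lead to the question {\it whether very large exponents can ever save an addition}.
The degree of $f$ gives no evident bound on them, because intermediate results of enormous degree may cancel.
Our main result answers this question.

\begin{theor}\label{main}
Let $K$ be a field of characteristic zero, and let $f\in K(x_1,\dots,x_m)$ be a non-zero quotient of two polynomials
of degree at most $d$, $d\ge1$. Assume that $L_+(f)\le A$ and set $N=m+3A+1$.
Then $f$ has a representation of length $A$ over $K$ whose exponents do not exceed
$$E=(2d)^{N^4}N^{3N^5}$$
in absolute value. In particular, $f$ is computed by a program with $A$ additions and
$O(N^6\log(2d)+N^7\log N)$ operations in total.
\end{theor}

The next two theorems settle the problems described above.
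In the first one, $f$ is given by the non-zero terms of a numerator and a denominator,
with coefficients and exponents written in binary.

\begin{theor}\label{computable}
Let the field of constants be $K=\R$ or $K=\C$. Then

{\rm 1)} $L_+(f)$, $f\in\Q(x_1,\dots,x_m)$, is computable in polynomial space;

{\rm 2)} $L_+^{\rm df}(f)$, $f\in\Q[x_1,\dots,x_m]$, is computable.
\end{theor}

\begin{theor}\label{hard}
There is a universal constant $C_{\ref{hard}}>0$ with the following property.
For every $n\ge2$ there is a non-zero $\Psi_n\in\Z[a_0,\dots,a_n]$ of degree at most $2^{C_{\ref{hard}}n^7\log n}$ such that, over $K=\C$,
$$L_+\Bigl(\sum_{j=0}^na_jx^j\Bigr)=n\quad\mbox{whenever}\quad\Psi_n(a_0,\dots,a_n)\ne0.$$
Hence, $L_+(f)=n$ for a proportion $1-o(1)$ of the polynomials of degree $n$ with coefficients in $\{1,2,\dots,2^{n^8}\}$.
Moreover, $L_+(f)=n$ for
$$f=\sum_{j=0}^n2^{2^{(j+1)n^8}}x^j$$
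if $n$ is sufficiently large.
\end{theor}

We have not tried to optimize the powers of $N$ and $n$.
We obtain no bound on the running time in the second part of Theorem~\ref{computable},
and that theorem does not cover programs whose constants are restricted to $\Z$ or $\Q$.

The order $\sqrt n$ is a real barrier for arguments that look only at the first $n+1$ Taylor coefficients.
Indeed, let $f=\sum a_jx^j$ be an integer polynomial of degree at most $n$ and let $b=\lceil\sqrt{n+1}\rceil$. The functions
$$\sum_{i=0}^{b-1}\frac{x^{ib}}{\varepsilon}\Bigl(\prod_{j=0}^{b-1}(1+\varepsilon x^j)^{a_{ib+j}}-1\Bigr)$$
have additive complexity at most $3b$ and tend to $f$ as $\varepsilon\to0$.
So no non-zero polynomial in the Taylor coefficients vanishes on all rational functions of additive complexity at most $3b$.

The proofs have two main ingredients.
The first (Proposition~\ref{envelope}) is a quantitative form of the weak conjecture on intersections with tori,
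a theorem of B.~Zilber \cite{Zilber}, B.~Poizat \cite{Poizat} and E.~Bombieri, D.~Masser and U.~Zannier \cite{BMZ};
see \cite{BD} for effective results on Shimura varieties.
We need an explicit dependence on the dimension and give a full proof, whose differential part is the argument of J.~Ax \cite{Ax}.
The second ingredient (Lemma~\ref{reduction} and Proposition~\ref{nonneg}) is a way of choosing new exponents
that keeps them integral, or non-negative.
Treating high powers as new variables is a familiar device in the theory of lacunary polynomials \cite{FMZ}.
An outline of the argument is given at the end of the next section.

\section{Preliminaries}

A representation involves only finitely many constants, and a finitely generated field of characteristic zero embeds into $\C$.
So we assume from now on that $K\subset\C$. We fix $m\ge1$, $A\ge0$, $N=m+3A+1$, and $f=f_1/f_2$ with $\deg f_1,\deg f_2\le d$.
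A shorter representation can be padded to length $A$ by identities $U=1+1$.

List the functions in \eqref{repr} as
$$(\varphi_1,\dots,\varphi_N)=(x_1,\dots,x_m,\;M_1,M_1',U_1,\;\dots,\;M_A,M_A',U_A,\;f).$$
Let $\cS=\{m+3,m+6,\dots,m+3A\}$ be the set of positions of the sums, let $\cG=\{1,\dots,m\}\cup\cS$,
and let $\cP$ consist of the remaining positions.
An {\it array} is a family $e=(e_{ij})$ indexed by $i\in\cP$, $j\in\cG$, $j<i$; its entries are integers unless stated otherwise.
Thus, a representation with array $e$ satisfies
$$\varphi_j=\varphi_{j-1}+\varphi_{j-2}\quad(j\in\cS),\qquad
\varphi_i=c_i\prod_j\varphi_j^{e_{ij}},\;\;c_i\in K^*\quad(i\in\cP).$$
We write $r_i(e)=\epsilon_i-\sum_je_{ij}\epsilon_j\in\Z^N$, where $\epsilon_1,\dots,\epsilon_N$ is the standard basis.

Let $\T=(\C^*)^N$, with coordinates $y_1,\dots,y_N$.
By a {\it subvariety} we mean an irreducible closed subvariety $Y\subset\T$ of positive dimension;
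$\deg Y$ is the degree of its closure in $\PP^N$.
By B\'ezout's inequality \cite{Heintz}, an irreducible component of the zero set of polynomials of degree at most $\delta$
has degree at most $\delta^N$.
For $a\in\Z^N$ put $y^a=\prod y_j^{a_j}$, and for $a\in\C^N$ put $\omega_a=\sum a_j\,dy_j/y_j$. The lattice of
multiplicative relations of $Y$ is
$$\Lambda(Y)=\{a\in\Z^N:\;y^a\mbox{ is constant on }Y\}.$$

\begin{lemma}\label{orders}
For every subvariety $Y$ there is an integer matrix $O$ with $N$ columns, linearly independent rows, and entries of absolute value
at most $\deg Y$, such that $\Lambda(Y)=\Z^N\cap\ker O$.
Moreover, $Oa=0$ for every $a\in\C^N$ such that $\omega_a$ restricts to zero on $Y$.
\end{lemma}
\begin{proof}
The countably many forms $\omega_a$, $a\in\Z^N\setminus\Lambda(Y)$, are non-zero on $Y$.
Hence there are a smooth point $p\in Y$ and a non-zero tangent vector $\tau\in T_pY$ on which none of them vanishes.
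Cutting $Y$ by a suitable affine subspace through $p$, we get an irreducible curve in $Y$ of degree at most $\deg Y$,
smooth at $p$ and tangent to $\tau$. Let $\Gamma$ be its smooth projective model.
Take for the rows of $O$ a maximal independent family among the vectors $(\ord_zy_1,\dots,\ord_zy_N)$, $z\in\Gamma$.
Each $y_j$ has at most $\deg Y$ zeros and at most $\deg Y$ poles on $\Gamma$, counted with multiplicity, which bounds the entries.

If $\omega_a$ vanishes on $Y$, then all its residues on $\Gamma$ are zero, so $Oa=0$. This applies to every $a\in\Lambda(Y)$.
Conversely, if $a\in\Z^N$ and $Oa=0$, then $y^a$ is constant on $\Gamma$. So $\omega_a(\tau)=0$ and $a\in\Lambda(Y)$.
\end{proof}

We call such a matrix $O$ an {\it order matrix} of $Y$.

We will need equations of low degree that define the tangent spaces of a subvariety.
Results of this type are known (see \cite{CP}); we derive a convenient one from the following standard theorem.
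Let $\mathfrak a$ be a non-zero ideal sheaf on $\PP^N$ and let $\mu$ be a log resolution of $\mathfrak a$.
Write $\sum s_iD_i$ for the divisor defined by $\mathfrak a$ on the resolution and $\sum b_iD_i$ for the relative canonical divisor.
For rational $\kappa>0$, the multiplier ideal $\cJ(\mathfrak a^\kappa)$ consists of the local functions $g$ with
$\ord_{D_i}g\ge\lfloor\kappa s_i\rfloor-b_i$ for all $i$.

\begin{theor}[Nadel, Mumford; {\cite[Corollary~9.4.15, Theorem~1.8.3]{Laz}}]\label{nadel}
Suppose that $\mathfrak a$ is generated by forms of degree $\delta$. Then
$H^i\bigl(\PP^N,\cJ(\mathfrak a^\kappa)(l-N-1)\bigr)=0$ for all $i\ge1$ and all integers $l>\kappa\delta$.
Consequently, for every integer $t\ge\kappa\delta$ the sheaf $\cJ(\mathfrak a^\kappa)$ is $t$-regular,
and $\cJ(\mathfrak a^\kappa)(t)$ is globally generated.
\end{theor}

\begin{lemma}\label{tangent}
Let a subvariety $Y$ of codimension $c$ be a component of the zero set of some polynomials of degree at most $\delta$.
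Then there are polynomials $g_1,\dots,g_c$ of degree at most $N\delta$ which vanish on $Y$
and have linearly independent differentials at a general point of $Y$.
\end{lemma}
\begin{proof}
Assume $c\ge1$. Homogenize the given polynomials to degree $\delta$, and let $\mathfrak a$ be the ideal sheaf they generate.
Choose a log resolution that factors through the blow-up of $\overline Y\subset\PP^N$, and set
$$\kappa=\min\bigl\{(b_i+1)/s_i:\;\mu(D_i)=\overline Y\bigr\}.$$
All these $s_i$ are positive, and the divisor coming from the blow-up has $b_i=c-1$. So $\kappa\le N$.

Consider the stalk of $\cJ(\mathfrak a^\kappa)$ at the generic point of $Y$.
A divisor whose image strictly contains $\overline Y$ has $s_i=0$ and imposes no condition.
If $\mu(D_i)=\overline Y$, then $\lfloor\kappa s_i\rfloor-b_i\le1$, with equality for some $i$.
Along such a divisor, units of the local ring have order zero and non-units have positive order.
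So the stalk is the maximal ideal.
By Theorem~\ref{nadel}, it is generated by polynomials of degree at most $N\delta$ that vanish on $Y$.
We choose $c$ of them that form a regular system of parameters.
\end{proof}

Next, we introduce two notions used in all that follows.
Let $O$ be an integer matrix with linearly independent rows and with columns $o_1,\dots,o_N$. Define
$$I(O)=\{j:\;o_j\notin{\rm span}(o_1,\dots,o_{j-1})\},\qquad F(O)=I(O)\cap\cP,$$
and, for an array $e$,
$$\rho_i(e)=Or_i(e)=o_i-\sum_je_{ij}o_j,\qquad i\in\cP.$$
The vectors $\rho_i(e)$, $i\in F(O)$, are always linearly independent, as one sees by looking at the largest index in a relation.
We say that $e$ {\it fits} $O$ if the whole family $(\rho_i(e))_{i\in\cP}$ has rank $|F(O)|$.
This means that all its minors of order $|F(O)|+1$ vanish, which is a system of polynomial equations in $e$ with integer coefficients.

Now let $Y$ be a subvariety on which
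\begin{equation}\label{eqs}
y_j=y_{j-1}+y_{j-2}\quad(j\in\cS),\qquad f_2(y_1,\dots,y_m)\,y_N=f_1(y_1,\dots,y_m).
\end{equation}
Let $O$ be an order matrix of $Y$, and let $\eta_j\in\C(Y)$ be the restriction of $y_j$.
If $j>m$ and $j\notin F(O)$, then $\eta_j$ is algebraic over $\C(\eta_1,\dots,\eta_{j-1})$:
either it is a sum, or $\Lambda(Y)$ contains a vector whose last non-zero coordinate is the $j$-th. Therefore
\begin{equation}\label{dim upper}
\dim Y\le m+|F(O)|.
\end{equation}
We call $Y$ a {\it lift of $f$} if it satisfies \eqref{eqs}, contains a point of $(K^*)^N$, and gives equality in \eqref{dim upper}.
In this case $\eta_1,\dots,\eta_m$ together with $\eta_i$, $i\in F(O)$, form a transcendence basis of $\C(Y)$.

\begin{lemma}\label{rebuild}
Let $Y$ be a lift of $f$ with order matrix $O$, and let an array $e$ fit $O$.
Then $f$ has a representation over $K$ with array $e$.
\end{lemma}
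\begin{proof}
Put $r=|F(O)|$. The vectors $\rho_i(e)$ generate a free abelian group of rank $r$.
Choose $w_1,\dots,w_r\in\Z^N$ so that the $Ow_l$ form its basis, and set $\zeta_l=\eta^{w_l}$.
Then $r_i(e)=\lambda_i+\sum_lq_{il}w_l$ with $q_{il}\in\Z$ and $\lambda_i\in\Lambda(Y)$.
The constant $\gamma_i=\eta^{\lambda_i}$ belongs to $K^*$, since $Y$ has a $K$-point. Thus
\begin{equation}\label{generic circuit}
\eta_i=\Bigl(\gamma_i\prod_l\zeta_l^{q_{il}}\Bigr)\prod_j\eta_j^{e_{ij}},\qquad i\in\cP.
\end{equation}
By \eqref{eqs}, \eqref{generic circuit} and induction, every $\eta_j$ lies in $K(\eta_1,\dots,\eta_m,\zeta_1,\dots,\zeta_r)$.
Since $\dim Y=m+r$, these $m+r$ generators are algebraically independent.
We identify $\eta_1,\dots,\eta_m$ with $x_1,\dots,x_m$; then $\eta_N=f(x)$ by \eqref{eqs}.

Write each $\eta_j$ as a quotient of non-zero polynomials from $K[x,\zeta]$.
As $K$ is infinite, we can substitute for $\zeta$ a point of $(K^*)^r$ at which all these polynomials remain non-zero elements of $K[x]$.
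The identities \eqref{eqs} and \eqref{generic circuit} then become the required representation.
\end{proof}

We can now outline the proofs.
A representation of $f$ parametrizes a subvariety $X\subset\T$ of dimension $m$, whose degree may be arbitrarily large.
The exponents enter only through the vectors $r_i(e)\in\Lambda(X)$, and we never estimate these vectors; we use only their linear span.
In Section~\ref{sec lift} we enlarge $X$ to a subvariety $Y$ of bounded degree, gaining one dimension for each relation that is lost.
This $Y$ turns out to be a lift of $f$, and the original array fits its order matrix $O$, whose entries are bounded.
Informally, the products indexed by $F(O)$ have become free variables, and all cancellations in the program hold identically in them.
By Lemma~\ref{rebuild}, any other array that fits $O$ also computes $f$.
We find a small one in Section~\ref{sec red} by reducing modulo a suitable integer.
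Non-negative exponents require a further use of the geometry of $Y$, and are treated in Section~\ref{sec nonneg}.

\section{Lifts of bounded degree}\label{sec lift}

\begin{prop}\label{envelope}
Let $X\subset\T$ be a subvariety and let $\delta_0$ be a positive integer. Then there is a subvariety $Y\supset X$ such that

{\rm 1)} every polynomial of degree at most $\delta_0$ vanishing on $X$ vanishes on $Y$;

{\rm 2)} $\deg Y\le(\delta_0N^{2N})^N$;

{\rm 3)} $\dim Y-\dim X\ge\rk\Lambda(X)-\rk\Lambda(Y)$.
\end{prop}
\begin{proof}
Let $Z_t\subset\T$ be the common zero set of all polynomials of degree at most $t$ that vanish on $X$,
and let $s(t)$ be the largest dimension of a component of $Z_t$ containing $X$.
The function $s$ is non-increasing and takes values in $\{1,\dots,N\}$.
So $s(\delta)=s(N^2\delta)$ for some $\delta=\delta_0N^{2j}$, $0\le j\le N$.
Let $Y\supset X$ be a component of $Z_{N^2\delta}$ of dimension $s(\delta)$.
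Then $Y$ is also a component of $Z_\delta$, which gives 2). Further,
\begin{equation}\label{transfer}
\mbox{a polynomial of degree at most $N^2\delta$ vanishing on $X$ vanishes on $Y$,}
\end{equation}
which gives 1). It remains to prove 3).

Let $c=N-\dim Y$ and let $g_1,\dots,g_c$ be as in Lemma~\ref{tangent}.
The rows ${\bf g}_i=(y_j\,\partial g_i/\partial y_j)_{j\le N}$ are linearly independent over $\C(Y)$.
Choose a basis $a_1,\dots,a_\lambda$ of $\Lambda(X)$, ordered so that ${\bf g}_1,\dots,{\bf g}_c,a_1,\dots,a_h$
is a basis of the $\C(Y)$-span of all the ${\bf g}_i$ and $a_l$.
Let $\Theta$ be a maximal minor of these $c+h$ rows that does not vanish on $Y$ (with $\Theta=1$ if $c+h=0$).
Only $c$ of the rows are non-constant, so $\deg\Theta\le N^2\delta$.
By \eqref{transfer}, there is a smooth point $p$ of $X$ with $\Theta(p)\ne0$.

At $p$, the forms $dg_1,\dots,dg_c,\omega_{a_1},\dots,\omega_{a_h}$ are linearly independent.
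Hence, near $p$, the variety $Y$ coincides with the manifold $\{g_1=\dots=g_c=0\}$,
and $\omega_{a_1},\dots,\omega_{a_h}$ are independent on $T_pY$. These forms vanish on $T_pX$, so
\begin{equation}\label{h bound}
h\le\dim Y-\dim X.
\end{equation}

Fix $l>h$. By Cramer's rule, near $p$ we have
\begin{equation}\label{cramer}
\omega_{a_l}=\sum_{k=1}^h\frac{\Theta_{lk}}{\Theta}\,\omega_{a_k}\quad\mbox{on }Y,
\end{equation}
where $\Theta_{lk}$ is obtained from $\Theta$ by replacing the row $a_k$ with $a_l$. In particular, $\deg\Theta_{lk}\le N^2\delta$.
Let $\phi_k$ be a branch of $\log y^{a_k}$ near $p$, so that $d\phi_k=\omega_{a_k}$.
The functions $\phi_1,\dots,\phi_h$ are part of a local coordinate system on $Y$.
By \eqref{cramer}, $\phi_l$ depends on these coordinates only, and the ratios $\Theta_{lk}/\Theta$ are its partial derivatives.
So these ratios are functions of $\phi_1,\dots,\phi_h$ as well.
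But $\phi_1,\dots,\phi_h$ are constant on $X$ near $p$.
Hence there are $\gamma_{lk}\in\C$ such that $\Theta_{lk}-\gamma_{lk}\Theta$ vanishes on $X$.
By \eqref{transfer}, it vanishes on $Y$.

Thus $\omega_a$ restricts to zero on $Y$ for each of the $\lambda-h$ linearly independent vectors
$a=a_l-\sum_k\gamma_{lk}a_k$, $l>h$.
Lemma~\ref{orders} yields $\rk\Lambda(Y)\ge\lambda-h$. Together with \eqref{h bound}, this proves 3).
\end{proof}

\begin{prop}\label{lift}
Suppose that $f$ has a representation over $K$ with array $e$. Then there is a lift of $f$ with an order matrix $O$
such that $e$ fits $O$ and the entries of $O$ do not exceed
$$\Delta_{\ref{lift}}=(2dN^{2N})^N$$
in absolute value.
\end{prop}
\begin{proof}
Let $X\subset\T$ be the Zariski closure of the image of the rational map $x\mapsto(\varphi_1(x),\dots,\varphi_N(x))$.
It has dimension $m$, contains $K$-points, and satisfies the equations \eqref{eqs}, whose degrees are at most $2d$.
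Also, $r_i(e)\in\Lambda(X)$ for all $i\in\cP$.
Let $Y$ be given by Proposition~\ref{envelope} with $\delta_0=2d$, and let $O$ be given by Lemma~\ref{orders}.
Then $Y$ satisfies \eqref{eqs}, and the entries of $O$ obey the stated bound.
Since $\Lambda(Y)\subset\Lambda(X)$, we get from \eqref{dim upper}
$$|F(O)|\le\rk\bigl(\rho_i(e)\bigr)_{i\in\cP}\le\rk\Lambda(X)-\rk\Lambda(Y)\le\dim Y-m\le|F(O)|.$$
So equality holds throughout, which means that $Y$ is a lift and $e$ fits $O$.
\end{proof}

\section{Reduction of the exponents and proof of Theorem~\ref{main}}\label{sec red}

\begin{lemma}\label{reduction}
Let $O$ be a non-zero integer matrix with $N$ columns, linearly independent rows, and entries of absolute value at most $\Delta$.
If some array fits $O$, then so does an array with entries of absolute value at most $N^N(N\Delta)^{N^3}$.
\end{lemma}
\begin{proof}
Write $I=I(O)$, $F=F(O)$, $J=I\setminus F\subset\cG$ and $H=(N\Delta)^N$.
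The columns $o_k$, $k\in I$, form an invertible matrix. Let $D\le H$ be the absolute value of its determinant.
By Cramer's rule, for $j\notin I$ we have
$$o_j=\sum_{k\in I,\,k<j}b_{jk}o_k,\qquad Db_{jk}\in\Z,\quad|b_{jk}|\le H.$$
For an array $e$, define vectors $p_j(e)\in\Q^J$ recursively:
$$p_j(e)=\begin{cases}\epsilon_j,&j\in J,\\ \sum_ke_{jk}\,p_k(e),&j\in F,\\ \sum_kb_{jk}\,p_k(e),&j\notin I.\end{cases}$$
They depend only on the rows of $e$ indexed by $F$.
The vector $p_j(e)$ is supported on indices at most $j$, and the coordinates of $D^{j-1}p_j(e)$ are polynomials in $e$ with integer coefficients.

The assignment $o_j\mapsto p_j(e)$ extends to a surjective linear map from the column space of $O$ to $\Q^J$.
Its kernel has dimension $|F|$ and contains the independent vectors $\rho_i(e)$, $i\in F$; so it is their span.
Therefore $e$ fits $O$ if and only if
$$z_i(e):=p_i(e)-\sum_ke_{ik}\,p_k(e)=0\qquad\mbox{for all }i\in\cP\setminus F.$$
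Note that $z_i(e)$ is supported on $\{j\in J:\,j<i\}$, and that the coordinates of $D^Nz_i(e)$ are integer polynomials in $e$.

Let $e$ fit $O$, and let $\bar e$ be the array of the least non-negative residues of the $e_{ij}$ modulo $D^N$.
Then $D^Nz_i(\bar e)\equiv D^Nz_i(e)=0$ modulo $D^N$, so $z_i(\bar e)\in\Z^J$.
Form $e'$ by adding $z_i(\bar e)$ to the $i$-th row of $\bar e$, for every $i\in\cP\setminus F$.
This does not change the vectors $p_j$, and $p_j=\epsilon_j$ for $j\in J$. Hence $z_i(e')=0$, and $e'$ fits $O$.

Finally, by induction $\|p_j(\bar e)\|_\infty\le(NH^N)^{j-1}$, and so $\|z_i(\bar e)\|_\infty\le2(NH^N)^{N-1}$.
The entries of $e'$ are thus at most $3(NH^N)^{N-1}\le(NH^N)^N=N^N(N\Delta)^{N^3}$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take a representation of length $A$, and let $Y$ and $O$ be given by Proposition~\ref{lift}.
By Lemma~\ref{reduction}, $O$ is fitted by an array with entries of absolute value at most
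$$N^N(N\Delta_{\ref{lift}})^{N^3}=(2d)^{N^4}N^{2N^5+N^3+N}\le E.$$
By Lemma~\ref{rebuild}, this is the array of a representation of $f$ over $K$.
There are fewer than $N^2$ powers to compute, and each takes $O(\log E)$ operations by repeated squaring.
\end{proof}

\section{Non-negative exponents and proof of Theorem~\ref{computable}}\label{sec nonneg}

The correction made in Lemma~\ref{reduction} can produce negative exponents,
and there is no general algorithm for solving polynomial equations in non-negative integers.
We will show that the equations attached to a lift are special: if they have no solution, then this follows from the axioms of discretely ordered rings.

Let $\cR\supset\Z$ be a {\it discretely ordered ring}, that is, an ordered commutative ring with no element strictly between $0$ and $1$.
Put $\cR_\Q=\cR\otimes\Q$.
An element of $\cR$ that lies between two integers is an integer.
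We call an element {\it infinite} if it exceeds every integer, and for positive $\xi,\xi'$ we write $\xi\gg\xi'$ if $\xi>s\xi'$ for every integer $s$.
The next lemma is close in spirit to the rounding method of A.~Frank and \'E.~Tardos \cite{FT}.

\begin{lemma}\label{scales}
Let infinite elements $\xi_1,\dots,\xi_n\in\cR$ satisfy a system of linear equations, not necessarily homogeneous, with integer coefficients.
Then the system has a solution in positive integers $\xi_a'$ such that $\xi_a'\ge N(\xi_b')^2$ whenever $\xi_a\gg\xi_b$.
\end{lemma}
\begin{proof}
In Smith normal form the system consists of equations $s\xi=s'$ with $s,s'\in\Z$.
If such an equation is solvable in $\cR$, it is solvable in $\Z$. So the system has an integer solution $\xi^0$.

Split the indices into classes $C_1,\dots,C_k$ so that, for $a\in C_i$ and $b\in C_j$, we have $\xi_a\gg\xi_b$ exactly when $i>j$.
We claim that for each $i$ the homogeneous system has an integer solution $v^i$ that is positive on $C_i$ and zero on $C_1\cup\dots\cup C_{i-1}$.
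Let $W$ be the projection of the space of its rational solutions to the coordinates in $C_1\cup\dots\cup C_i$.
The projection of $\xi-\xi^0$ satisfies the rational equations defining $W$.
Divide it by some $\xi_a$, $a\in C_i$, in the field of fractions of $\cR$, and replace each coordinate by the real number infinitely close to it.
We get a vector of $W\otimes\R$ that is positive on $C_i$ and zero on the lower classes.
By density, $W$ contains a vector with the same properties. Lifting it and clearing denominators, we obtain $v^i$.

For an integer $\tau$, put $\xi'=\xi^0+\sum_i\tau^{3^i}v^i$. If $a\in C_i$, then $\xi_a'=(v_a^i+o(1))\,\tau^{3^i}$ as $\tau\to\infty$.
So any sufficiently large $\tau$ will do.
\end{proof}

\begin{prop}\label{nonneg}
Let $Y$ be a lift of $f$ with order matrix $O$. Suppose that $O$ is fitted by an array $e$ of non-negative elements of a discretely ordered ring $\cR$.
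Then $O$ is fitted by an array of non-negative integers.
\end{prop}
\begin{proof}
Let $F=F(O)$ and let $V$ be the column space of $O$ over $\Q$.
Choose real numbers $\tau_i$, $i\in F$, linearly independent over $\Q$.
On the field generated by the transcendence basis of $\C(Y)$, take the monomial valuation that is trivial on $\C(\eta_1,\dots,\eta_m)$
and has value $\tau_i$ at $\eta_i$, $i\in F$. Extend it to a real valuation $\nu$ of $\C(Y)$.
The function $\eta_j$ is algebraic over the field generated by the basis elements with indices at most $j$.
So $\nu(\eta_j)$ is a rational combination of the $\tau_i$ with $i\le j$.
Sending $o_j$ to the coefficients of this combination defines a surjective linear map $\bar\nu:V\to\Q^F$.
Let $B=\ker\bar\nu$; it has codimension $|F|$ in $V$.

The vectors $\bar\nu(\rho_i(e))$, $i\in F$, form a unitriangular matrix over $\cR_\Q$.
Hence $V\otimes\cR_\Q$ is the direct sum of $B\otimes\cR_\Q$ and the span of $\rho_i(e)$, $i\in F$.
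Let $\pi$ be the projection onto the first summand, and put $p_j=\pi(o_j)$.
Since $e$ fits $O$, we have $\pi(\rho_i(e))=0$ for all $i\in\cP$, that is,
$$p_i=\sum_ke_{ik}\,p_k,\qquad i\in\cP.$$
For $1\le t\le N+1$, define the additive monoid
$$\cK_t=B+\sum_{k\in\cG,\,k<t}\cR_{\ge0}\,p_k.$$
We stress that the elements of $B$ have rational coordinates. Consider the following two statements.

\smallskip
$({\rm A}_t)$, for $t\in\cG$: we have $p_t=\beta_t+\sum_{k\in\cG,\,k<t}z_{tk}\,p_k$, where $\beta_t\in B$ and each $z_{tk}$ is zero or infinite.

\smallskip
$({\rm B}_t)$, for $t\le N+1$: there are a linear projection $\pi':V\to B$ and non-negative integers $e'_{ik}$, defined for the rows $i<t$, such that
$$\pi'(\rho_i(e'))=0\quad\mbox{and}\quad\pi(\rho_i(e'))\in\cK_t\qquad\mbox{for all }i\in\cP,\;i<t.$$

For $t\le m$ we have $o_t\in B$, so $({\rm A}_t)$ holds. The two steps below prove all the statements by induction.
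As $\dim\ker\pi'=|F|$, the array $e'$ in $({\rm B}_{N+1})$ fits $O$, which will complete the proof.

\medskip
{\bf Step 1.} {\it If $({\rm A}_j)$ holds for all $j\in\cG$, $j<t$, then $({\rm B}_t)$ holds.}

In this step $i\in\cP$ and $j,k\in\cG$, and all three are less than $t$.
The matrix $Z=(z_{jk})$ is strictly lower triangular. Put $\hat Z=Z+Z^2+\dots$.
Write the $i$-th row of $e$ as $e_i^0+e_i^\infty$, where $e_i^0$ collects the integer entries and $e_i^\infty$ the infinite ones.
Put $\hat e_i=e_i^\infty({\rm Id}+\hat Z)$. Then
\begin{equation}\label{linear}
\pi(o_j)=\beta_j+\sum_k\hat z_{jk}\beta_k,\qquad
\pi(o_i)=\sum_ke_{ik}^0\,\pi(o_k)+\sum_k\hat e_{ik}\beta_k.
\end{equation}
Every non-zero $\hat z_{jk}$ and $\hat e_{ik}$ is infinite.
Expand $\hat e_{ik}$ as a sum of non-negative products over decreasing chains of indices.
Keeping only the chains through $j$, we get $\hat e_{ik}\ge\hat e_{ij}\hat z_{jk}$. So
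\begin{equation}\label{dominate}
\hat e_{ik}\gg\hat e_{ij}\quad\mbox{and}\quad\hat e_{ik}\gg\hat z_{jk}\qquad\mbox{whenever }\hat e_{ij}\hat z_{jk}\ne0.
\end{equation}

Regard \eqref{linear}, together with the condition that $\pi$ is the identity on $B$, as a linear system with rational coefficients.
Its unknowns are the matrix entries of $\pi$ (as a map into $B$) and the non-zero $\hat z_{jk}$, $\hat e_{ik}$.
Eliminate the entries of $\pi$ by Gaussian elimination over $\Q$, and apply Lemma~\ref{scales}.
We obtain a projection $\pi':V\to B$ and non-negative integers $\hat z'_{jk}$, $\hat e'_{ik}$ which satisfy \eqref{linear}
and have the same zero pattern as before. By \eqref{dominate}, they also satisfy
$\hat e'_{ik}\ge N\hat e'_{ij}\hat z'_{jk}$ for all $i,j,k$.

Let $w_i=\hat e_i'({\rm Id}+\hat Z')^{-1}$. This is an integer vector with
$w_{ik}=\hat e'_{ik}-\sum_{j>k}w_{ij}\hat z'_{jk}$, and downward induction on $k$ shows that $0\le w_{ik}\le\hat e'_{ik}$.
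Set $e_i'=e_i^0+w_i$. From \eqref{linear} for $\pi'$ we get
$\sum_kw_{ik}\pi'(o_k)=\sum_k\hat e'_{ik}\beta_k$, and therefore $\pi'(\rho_i(e'))=0$.

It remains to consider
\begin{equation}\label{difference}
\pi(\rho_i(e'))=\sum_je_{ij}^\infty\,p_j-\sum_kw_{ik}\,p_k.
\end{equation}
If $w_{ik}\ne0$, then $\hat e_{ik}\ne0$. So there is an index $j=j(k)$ with $e^\infty_{ij}$ infinite and either $j=k$ or $\hat z_{jk}\ne0$.
By $({\rm A}_j)$ we have $p_j-p_k\in\cK_t$ if $z_{jk}\ne0$; adding along a chain, we get the same if $\hat z_{jk}\ne0$.
Now \eqref{difference} equals
$$\sum_{k:\,w_{ik}\ne0}w_{ik}\,(p_{j(k)}-p_k)+\sum_j\Bigl(e_{ij}^\infty-\sum_{k:\,j(k)=j}w_{ik}\Bigr)p_j.$$
The coefficients in the second sum are non-negative, because integers are subtracted only from infinite elements.
So the vector belongs to $\cK_t$.

\medskip
{\bf Step 2.} {\it Let $t\in\cS$. If $({\rm B}_t)$ holds and $({\rm A}_j)$ holds for all $j\in\cG$, $j<t$, then $({\rm A}_t)$ holds.}

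For $i\in\cP$, $i<t$, put $\theta_i=\eta^{r_i(e')}$, so that $\eta_i=\theta_i\prod_k\eta_k^{e'_{ik}}$.
The exponents $e'_{ik}$ are non-negative. By \eqref{eqs} and induction, $\eta_t$ is therefore a polynomial in $\eta_1,\dots,\eta_m$ and the $\theta_i$.
To a monomial $\theta^b$ associate the vector $\sum_ib_i\rho_i(e')\in\ker\pi'$.
Two monomials with the same vector differ by a constant factor, by the definition of $O$.
Two monomials with different vectors have different valuations, since $\ker\pi'\cap\ker\bar\nu=0$.
Collecting proportional monomials, we write $\eta_t$ as a sum of monomials $\theta^b$ of pairwise distinct valuations,
with non-zero coefficients from $\C[\eta_1,\dots,\eta_m]$.
Hence $\nu(\eta_t)=\nu(\theta^b)$ for some vector $b$ of non-negative integers. In other words,
$$o_t-\sum_ib_i\rho_i(e')\in B.$$
Applying $\pi$ and using $({\rm B}_t)$, we get $p_t\in\cK_t$.
Finally, in an expression for $p_t$ as an element of $\cK_t$, substitute $({\rm A}_k)$ for each $p_k$ that has an integer coefficient.
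This gives $({\rm A}_t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{computable}]
Both complexities are at most the number of terms in the input.
So it suffices to decide, for $A$ not exceeding this number, whether $f$ has a suitable representation of length $A$.

First, fix an array $e$. Repeated squaring turns it into a program with inputs $x$ and unknown constants $c=(c_i)_{i\in\cP}$,
whose length is polynomial in the bit size of $e$.
Let ${\rm Run}(c,x,g)$ state that $g$ is the list of the values of all the steps, and that all the entries of $c,x,g$ are non-zero.
If it holds for some $x$, then, with the same $c$, it holds for a Zariski dense set of $x$.
Hence $f$ has a representation with array $e$ if and only if the following sentence is true in $K$:
\begin{equation}\label{sentence}
\exists c\;\Bigl[\exists x,g\;{\rm Run}(c,x,g)\;\wedge\;\forall x,g\;\bigl({\rm Run}(c,x,g)\Rightarrow f_2(x)\,g_{\rm out}=f_1(x)\bigr)\Bigr].
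\end{equation}
We compute $f_1(x)$ and $f_2(x)$ with further universally quantified variables, and separate real and imaginary parts if $K=\C$.
The result is a sentence over $\R$ of polynomial size, with quadratic polynomials and two blocks of quantifiers.
Sentences over $\R$ with a fixed number of blocks are decidable in polynomial space \cite{Renegar}, \cite{BPR}.

{\bf 1)} By Theorem~\ref{main}, it is enough to test the arrays with entries at most $E$ in absolute value.
They have polynomial bit size, and we test them one after another in the same space.

{\bf 2)} Consider the finitely many non-zero integer matrices $O$ with $N$ columns, independent rows, and entries at most $\Delta_{\ref{lift}}$ in absolute value.
Call $O$ {\it admissible} if there is $p\in(K^*)^N$ such that the set
$$\bigl\{y\in\T:\;y\mbox{ satisfies \eqref{eqs}, and }y^a=p^a\mbox{ for all }a\in\Z^N\cap\ker O\bigr\}$$
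contains $p$ and has complex dimension at least $s=m+|F(O)|$ at $p$.
The last condition says that its intersection with every ball around $p$ has a coordinate projection to $\C^s$ with non-empty interior.
So admissibility is a first-order sentence over $\R$, and we can list all admissible matrices.
Let $\sigma(O)$ be the sentence ``some array with non-negative entries fits $O$'' in the language of ordered rings.

If $f$ has a division-free representation of length $A$, then, by Proposition~\ref{lift}, $\sigma(O)$ is true in $\Z$ for some admissible $O$.

Conversely, let $O$ be admissible and let $\sigma(O)$ be true in some discretely ordered ring.
Let $Y\ni p$ be a component of the above set of dimension at least $m+|F(O)|$, and let $O'$ be its order matrix.
Then $\ker O\subset\ker O'$, so $F(O')\subset F(O)$.
By \eqref{dim upper}, $F(O')=F(O)$ and $Y$ is a lift of $f$.
The rows of $O'$ are rational combinations of the rows of $O$, so an array fitting $O$ also fits $O'$.
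By Proposition~\ref{nonneg} and Lemma~\ref{rebuild}, $f$ has a division-free representation of length $A$.

Now run two searches in parallel.
The first enumerates the arrays of non-negative integers and tests \eqref{sentence} for each of them.
The second looks for a formal proof, from the axioms of discretely ordered rings, that $\sigma(O)$ fails for all admissible $O$.
If $L_+^{\rm df}(f)\le A$, then only the first search succeeds.
Otherwise all these $\sigma(O)$ fail in every discretely ordered ring and, by G\"odel's completeness theorem, only the second search succeeds.
\end{proof}

\section{Integer polynomials and proof of Theorem~\ref{hard}}

With finitely many arrays left, counting parameters becomes effective over $\Z$.
We use Siegel's lemma and rapidly growing coefficients in the manner of V.~Strassen \cite{Strassen}.

\begin{proof}[Proof of Theorem~\ref{hard}]
The upper bound is Horner's rule. Let $f=\sum_{j=0}^na_jx^j\ne0$ and $L_+(f)\le n-1$.
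We apply Theorem~\ref{main} with $m=1$, $A=n-1$, $d=n$. Then $N=3n-1$ and $\log E=O(n^5\log n)$.
For $i=1,\dots,n-1$ in turn, divide $M_i,M_i',U_i$ by the constant in $M_i$ and adjust the later constants.
This keeps the array $e$ and leaves only $n$ constants, which we denote by $c=(c_1,\dots,c_n)$.

For a non-zero integer polynomial, call its {\it size} the maximum of its degree and the binary logarithm of the sum of the absolute values of its coefficients.
The size of a product is at most the sum of the sizes.
Treating $c$ as variables, write each $\varphi_j$ as a fraction of elements of $\Z[c,x]$, by the usual rules and without cancelling.
Each step multiplies the largest size by at most $NE$.
So we get $G,H\in\Z[c,x]$ of size at most $S=(NE)^N$, depending only on $e$, such that at the actual constants $H(c,\cdot)\ne0$ and $fH=G$.

Write $G=\sum g_i(c)x^i$ and $H=\sum h_i(c)x^i$. Let $s\le S$ be the least index with $h_s\ne0$ at the actual constants.
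Comparing the coefficients of $x^s,\dots,x^{s+n}$, we get the triangular system
$$\sum_{i=0}^ja_i\,h_{s+j-i}(c)=g_{s+j}(c),\qquad j=0,\dots,n.$$
By Cramer's rule, $a_j=R_j(c)/R(c)$ with $R=h_s^{n+1}$.
The polynomials $R,R_j\in\Z[c]$ depend only on $(e,s)$ and have size at most $S'=2(n+1)S$.

Put $q=2\bigl(2(n+1)S'\bigr)^n$, so that $\log q=O(n^7\log n)$.
We look for integers $\psi_\mu$, $\mu\in\{0,\dots,q-1\}^{n+1}$, not all zero, such that
$$\sum_\mu\psi_\mu\,R^{(n+1)q-|\mu|}\prod_{j=0}^nR_j^{\mu_j}=0\quad\mbox{in }\Z[c].$$
Each product here has size at most $(n+1)qS'$.
So this is a linear system in $q^{n+1}$ unknowns, with at most $((n+1)qS'+1)^n\le q^{n+1}/2$ equations
and with coefficients at most $2^{(n+1)qS'}$ in absolute value.
By Siegel's lemma, it has a non-zero integer solution with
$$|\psi_\mu|\le q^{n+1}2^{(n+1)qS'}\le2^{q^2}.$$
The non-zero polynomial $\Psi_{e,s}=\sum\psi_\mu a^\mu$ can be chosen to depend only on $(e,s)$, and it vanishes at the coefficients of $f$.

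There are at most $(2E+1)^{N^2}(S+1)=2^{O(n^7\log n)}$ pairs $(e,s)$.
Hence $\Psi_n=a_n\prod_{e,s}\Psi_{e,s}$ has the required properties.
By the Schwartz--Zippel lemma, it vanishes on at most a proportion $2^{-n^8}\deg\Psi_n=o(1)$ of $\{1,\dots,2^{n^8}\}^{n+1}$.

Finally, let $Q=2^{n^8}$; for large $n$ we have $Q>q^2$.
Then $\Psi_{e,s}(z,z^Q,\dots,z^{Q^n})$ is a non-zero polynomial in $z$ with the same non-zero coefficients as $\Psi_{e,s}$.
By Cauchy's bound, its roots have absolute value less than $1+2^{q^2}\le2^Q$.
So $\Psi_n$ does not vanish at $a_j=2^{Q^{j+1}}$, $j=0,\dots,n$, and the theorem is proved.
\end{proof}

\end{document}
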